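\documentclass[onecolumn]{IEEEtran}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{claim}{Claim}
\newtheorem{fact}{Fact}
\newtheorem{definition}{Definition}
\newtheorem{example}{Example}
\newtheorem{remark}{Remark}
\newcommand{\LCS}{\mathrm{LCS}}
\newcommand{\avg}{\operatorname{avg}}

\begin{document}
\title{Codes for Correcting Online Deletions at Capacity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the channel in which an adversary reads a $q$-ary codeword one symbol at a time and may delete each symbol as it arrives, up to a fraction $\delta$ of the codeword. The adversary has unlimited computing power, and the encoder shares no key with the decoder. We prove that the capacity of this online deletion channel is exactly $1-H_q(\delta)$ for all $\delta\le\delta_q$. The constant $\delta_q$ is determined by the Chv\'atal--Sankoff constant; it exceeds $0.02$ for $q=2$ and tends to $1$ as $q$ grows. The capacity is achieved by explicit codes with polynomial time encoding and decoding. They extend the Guess \& Check method of Kas Hanna and El Rouayheb to a linear number of deletions. When the decoder may output a list of polynomial size, both the capacity formula and the construction hold for every $\delta<1-1/q$.
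\end{abstract}

\section{Introduction}
Deletions are usually modeled either as independent random events or as the work of an adversary who sees the whole codeword in advance. In neither model is the optimal rate known. An adversary who interferes with a live transmission lies between the two: it reacts to everything sent so far, but it cannot see the future. Such an adversary is called \emph{online}, or causal. In this paper we ask for the capacity of the online deletion channel, and for efficient codes that achieve it.

\subsection{Related work}
For online substitutions and erasures, Chen, Jaggi and Langberg~\cite{CJL15,CJL19} determined the capacity, matching upper bounds from~\cite{DJLS,BS}. Li \emph{et al.}~\cite{Li} gave efficient capacity-achieving codes for online binary erasures. Efficient codes of optimal rate were constructed in~\cite{GS,SS} for bit flips made by an online channel with small memory.

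Online deletions were studied by Guruswami and Li~\cite{GL}. They showed that deterministic binary codes of positive rate tolerate a fraction of online deletions approaching $1/2$ if and only if this is possible for worst-case deletions. The worst-case threshold is at least $\sqrt2-1$~\cite{BGH} and is strictly below $1/2$~\cite{GHL}.

To our knowledge, the available bounds on the online capacity come from the two neighboring models. Write $h=H_2$. For small $\delta$, binary worst-case codes of rate $1-(2+o(1))h(\delta)$ exist~\cite{Lev}, and the explicit codes of~\cite{CJLW,Hae} have rate $1-\mathcal O(\delta\log^2(1/\delta))$. An upper bound is the capacity for independent deletions, which was expanded around $\delta=0$ in~\cite{KM}. For list decoding of worst-case deletions, random codes reach rate $1-H_q(\delta)$~\cite{HSS}, and Con, Doron and Ribeiro~\cite{CDR} recently showed that this is asymptotically tight for $q=2$ as $\delta\to0$.

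Our starting point is the Guess \& Check (GC) method of Kas Hanna and El Rouayheb~\cite{GC,KE}. Their decoder works with blocks of logarithmic length, guesses how the deletions are placed among the blocks, and tests each guess against parities. A constant number of spare parity symbols pays for polynomially many wrong guesses. The number of guesses is polynomial when the deletions are few~\cite{GC} or are localized in a few windows~\cite{KE}. For $\delta n$ unrestricted deletions it is superpolynomial.

\subsection{Contributions}
We localize the \emph{checks} rather than the deletions. Each check involves one parity block of logarithmic length, so the decoder has to guess only where that block lies in the received word. The encoder decides at the last moment which data a parity block will cover, which stops an online adversary from concentrating its damage.

This gives the following results. (i)~We construct explicit polynomial time codes of rate approaching $1-H_q(\delta)$ that uniquely decode a fraction $\delta\le\delta_q$ of online deletions. (ii)~We give an online adversary that defeats every code of higher rate, so the capacity is determined in this range. (iii)~For list decoding we determine the capacity, and achieve it efficiently, for every $\delta<1-1/q$. We do not determine the unique decoding capacity for $\delta>\delta_q$.

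Several ingredients besides GC decoding are borrowed. Sending rounds with fresh private randomness, list decoding a prefix, and choosing from the list with the suffix is the strategy of~\cite{CJL15}. Pruning a list with a hash appears in~\cite{Lan,GS}, and spreading noise with a random permutation in~\cite{Smi,GS}. The outer code is from~\cite{GR,GW}. Our adversary manages its budget by a standard dual ascent rule.

\subsection{Organization}
Section~\ref{s:prelim} defines the model and collects standard tools. Section~\ref{s:main} states the main results, and Section~\ref{s:ex} illustrates two of the ideas. The code is described in Section~\ref{s:code} and extended to list decoding in Section~\ref{s:list}. The main theorems are proved in Sections~\ref{s:p1} and~\ref{s:p2}.

\section{Preliminaries}\label{s:prelim}
Fix $q\ge2$ and let $\Sigma=\mathbb Z_q$. We write $t^+=\max(t,0)$ and
\[
H_q(t)=t\log_q(q-1)-t\log_qt-(1-t)\log_q(1-t).
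\]
An encoder maps a message $\mathbf u$ to a codeword $\mathbf x\in\Sigma^n$. It may use private randomness, which is given to neither the adversary nor the decoder. The rate is $\frac1n\log_q$ of the number of messages.

An \emph{online adversary} knows the code and the message and may be randomized. After seeing $x_1,\dots,x_j$, it decides irrevocably whether to delete $x_j$. It makes at most $\delta n$ deletions. The decoder receives the word $\mathbf y$ formed by the remaining symbols. A \emph{decoding failure} is any outcome other than the output $\mathbf u$, and $\Pr(F)$ is its largest probability over all messages and adversaries. The capacity $C_q(\delta)$ is the supremum of the rates achievable with $\Pr(F)\to0$.

Let $\LCS$ denote the length of a longest common subsequence. For independent uniform $\mathbf a,\mathbf a'\in\Sigma^m$, the ratio $\mathbb E\,\LCS(\mathbf a,\mathbf a')/m$ converges to its supremum $\gamma_q$, the Chv\'atal--Sankoff constant, and $1/q<\gamma_q<1$~\cite{CS}. It is known that $\gamma_2\le0.82628$~\cite{Lue} and that $\gamma_q\sqrt q\to2$~\cite{KLM}. We use four standard facts.

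\begin{fact}\label{f:sub}
Suppose that $A,B>0$ satisfy
\begin{equation}\label{e:AB}
q^{A-1}+(1-1/q)\,q^{-B}\le1.
\end{equation}
Then a fixed word of length $j$ is a subsequence of a uniform word of length $m$ with probability at most $q^{-((A+B)j-Bm)}$.
\end{fact}
Indeed, greedy matching shows that this probability is $\Pr(S\ge j)$ for $S\sim\mathrm{Bin}(m,1/q)$, and \eqref{e:AB} gives $\mathbb E\,q^{(A+B)S-Bm}\le1$. Note that \eqref{e:AB} forces $A<1$.

\begin{fact}\label{f:lcs}
Independent uniform words of lengths $j$ and $j'$ have expected $\LCS$ at most $\gamma_q(j+j')/2$.
\end{fact}
To see this, append an independent pair of lengths $j'$ and $j$, which gives two words of length $j+j'$.

\begin{fact}\label{f:ind}
For constant $L$ and a finite set $X$, there is an explicit family of functions $X\to\Sigma^m$, of size polynomial in $|X|q^m$, whose values at any $L$ distinct points are independent and uniform.
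\end{fact}
One takes polynomials of degree less than $L$ over an extension field, separately for each prime factor of $q$.

\begin{fact}[List recovery of folded Reed--Solomon codes~\cite{GR,GW}]\label{f:frs}
For every $\rho\in(0,1/2)$ and $\Lambda$ there is an integer $f$ with the following property. For all large $M$ and every prime power $P>fM$, there is an explicit code of length $M$ over $GF(P)^f$ with $P^{\lfloor(1-2\rho)fM\rfloor}$ codewords. Given at most $\Lambda$ candidates for each position, one can find all codewords that agree with a candidate in at least $(1-\rho)M$ positions in deterministic time $P^{\mathcal O(1)}$. The exponent depends only on $\rho$ and $\Lambda$.
\end{fact}

\begin{table}[h]
\centering
\caption{Main parameters of the code.}
\begin{tabular}{|c|l|}
\hline
Symbol & Meaning\\ \hline
$T$ & number of rounds, a constant\\
$D$ & number of packets merged at a time, a constant\\
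$M$ & length of the outer code\\
$\ell$, $Q$ & segment length $\ell=\Theta(\log n)$, and $Q=q^\ell$\\
$k$ & number of segments in an outer symbol, a constant\\
$n_0$, $n$ & round length $n_0=M\ell$, and block length $n=Tn_0$\\
$b$ & period of the mask, $b=\Theta(\log n)$\\ \hline
\end{tabular}
\end{table}

\section{Main Results}\label{s:main}
Consider the function
\[
\Psi(\beta)=\gamma_q\log_q\big(q(1-\beta)\big)+(1-\gamma_q)\log_q\frac{q\beta}{q-1}.
\]
On $(0,1-\gamma_q]$ it increases from $-\infty$ to $1-H_q(1-\gamma_q)>0$. Let $\delta_q$ be its root in this interval, and define
\[
R_q(\delta)=\begin{cases}
1-H_q(\delta), & 0<\delta\le\delta_q,\\[3pt]
\big(1-H_q(\delta_q)\big)\dfrac{1-\gamma_q-\delta}{1-\gamma_q-\delta_q}, & \delta_q<\delta<1-\gamma_q.
\end{cases}
\]
Implied constants may depend on $q$, $\delta$ and $\varepsilon$.

\begin{theorem}[Explicit codes]\label{t:code}
Let $0<\delta<1-\gamma_q$ and $\varepsilon>0$. For every large $n$ there is a code of length $n$ for $\delta n$ online deletions with:
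\begin{enumerate}
\item Rate: at least $R_q(\delta)-\varepsilon$.
\item Complexity: construction, encoding and decoding take time $n^{\mathcal O(1)}$. The construction and the decoder are deterministic, and the encoder uses $\mathcal O(\log n)$ bits of private randomness.
\item Probability of decoding failure: $\Pr(F)=\mathcal O((\log n)/n)$.
\end{enumerate}
\end{theorem}

\begin{theorem}[Strong converse]\label{t:conv}
Let $0<\delta\le1-1/q$ and $\varepsilon>0$. There is an online adversary, which makes at most $\delta n$ deletions and depends on neither the code nor the message, with the following property. If a code has rate at least $1-H_q(\delta)+\varepsilon$ and its decoder outputs a list of at most $q^{\varepsilon n/2}$ messages, then a uniformly chosen message appears in the list with probability at most $q^{-\Omega(n)}$.
\end{theorem}

\begin{corollary}\label{c:cap}
For $0<\delta\le\delta_q$,
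\[
C_q(\delta)=1-H_q(\delta).
\]
Moreover, $\delta_2>0.02$, and $\delta_q\ge1-\mathcal O((\ln q)/\sqrt q)$ with an absolute implied constant.
\end{corollary}
The formula is immediate from the two theorems. For $q=2$ we have
\[
\Psi(0.02)\le1+0.82628\log_20.98+0.17372\log_20.02<-0.004.
\]
For large $q$, use $\gamma_q=\mathcal O(1/\sqrt q)$ and $\Psi(\beta)\ln q\le\gamma_q\ln q-(1-\gamma_q)\big(1-\beta-\frac1{q-1}\big)$.

\begin{remark}
The linear part of $R_q$ is only a lower bound. For $q=2$ it is not tight near $1-\gamma_2$, where the codes of~\cite{BGH} still have positive rate.
\end{remark}

\emph{Comparison to recent work:} Let $q=2$.
\begin{enumerate}
\item For small $\delta$, the redundancy $h(\delta)$ is asymptotically half that of the nonconstructive codes of~\cite{Lev}. It is smaller than the guarantee of~\cite{CJLW,Hae} by a factor of order $\log(1/\delta)$. Those codes correct worst-case deletions with zero error, which ours do not.
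\item Independent deletions have capacity $1+\delta\log_2\delta-(1.154\ldots)\delta+o(\delta)$~\cite{KM}, while $1-h(\delta)=1+\delta\log_2\delta-(1.442\ldots)\delta+o(\delta)$. So at low noise online deletions are strictly more harmful than random ones. For bit flips the two capacities agree at low noise~\cite{CJL15}.
\item The upper bound of~\cite{CDR} is tight only in the limit $\delta\to0$, and its adversary may see the whole codeword. Theorem~\ref{t:conv} has no error term in $\delta$ and uses an online adversary.
\end{enumerate}

\section{Examples}\label{s:ex}
\begin{example}[The adversary]
The adversary remembers the last symbol it let through, initially $0$. It keeps every symbol equal to that one, and deletes any other symbol with probability $a$. Consider the inputs
\[
0\,\underline1\,\underline1\,0\,1\,\underline0\,\underline0\,1
\qquad\text{and}\qquad
\underline1\,0\,0\,1\,\underline0\,\underline0\,\underline0\,1 .
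\]
For each of them, deleting the underlined symbols is the only way for the adversary to produce $0011$. Both patterns have probability $a^4(1-a)$, so the output gives no reason to prefer either input.
\end{example}

\begin{example}[Grouping at the last moment]
Suppose that the decoder has narrowed four pieces of data down to $Q^6$, $Q^6$, $1$ and $1$ candidates. The encoder forms two pairs and sends a parity block for each. Suppose that each block, after deletions, divides the number of candidates by $Q^6$. If the two uncertain pieces form a pair, then $Q^6$ candidates remain and the other block is wasted. If they are separated, all four pieces are recovered. An adversary who knows the pairing in advance can arrange the first outcome. Our encoder draws large groups at random after the earlier damage is done, so that almost all groups inherit nearly the average uncertainty.
\end{example}

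\section{Encoding and Decoding for Online Deletions}\label{s:code}
\subsection{Choice of the parameters}
Put $\beta=\min(\delta,\delta_q)$ and start from the positive numbers
\begin{equation}\label{e:beta}
A=\log_q\big(q(1-\beta)\big),\qquad B=\log_q\frac{q-1}{q\beta}.
\end{equation}
They satisfy \eqref{e:AB}. Since $\Psi(\beta)\le0$, they also satisfy
\begin{equation}\label{e:gamma}
\gamma:=\frac B{A+B}\ge\gamma_q.
\end{equation}
The number $R:=(1-\delta)A-\delta B$ equals $R_q(\delta)$. Decreasing $A$ and increasing $B$ slightly preserves \eqref{e:AB} and \eqref{e:gamma} and changes $R$ as little as we wish. We may therefore assume that $A$, $B$ and $\varepsilon$ are rational and that $\varepsilon<R$, and aim for rate $R-\varepsilon$.

Choose the following constants in order.
\begin{itemize}
\item $\rho=\varepsilon/8$ and $\alpha=\varepsilon/(24(A+B))$.
\item An integer $T\ge\max(1/\alpha,40/\varepsilon)$ with $(T+1)e^{-\varepsilon T/10}\le\rho/4$.
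\item $k=\lfloor(R-\varepsilon/2)T\rfloor\ge1$ and $\eta=\rho/(4T(T+1))$.
\item A power of two $D\ge\max(k^2/\eta^2,\,4(A+B+1))$.
\item $L=2D^T+2$ and $\Lambda=\lceil2TLD^{2T}/\rho\rceil$.
\item $f$ from Fact~\ref{f:frs}, and $\kappa=\max(4D^T,2f)$.
\end{itemize}
Let $M$ be a large power of two, and let $\ell$ be any integer with $M^\kappa\le Q=q^\ell\le M^{3\kappa}$. Set $n_0=M\ell$, $n=Tn_0$ and $M_i=M/D^i$.

The freedom in $\ell$ means that every large integer exceeds such an $n$ by less than $TM=o(n)$. Other lengths are handled by designing the code for a slightly larger $\delta$ and appending zeros. This works because $R_q$ is continuous and the decoder reads only the first $\lceil(1-\delta)n\rceil$ received symbols. For the same reason we may take $\delta$ rational.

\subsection{Encoding}
The codeword consists of $T$ \emph{rounds} of length $n_0$. All random choices below are independent.

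\emph{1) Outer code.} Let $P$ be the largest power of two with $P^f\le Q^k$, so that $P>M^2/2>fM$. Encode $\mathbf u$ by Fact~\ref{f:frs} and write each outer symbol as a word in $\Sigma^{k\ell}$. The $M$ positions are called \emph{leaves}, or packets of level $0$, and these words are their \emph{contents}.

The next three steps are performed for $i=1,\dots,T$.

\emph{2) Grouping.} Index the packets of level $i-1$ by $\{1,\dots,D\}\times GF(M_i)$. Draw uniform affine permutations $\pi_{i,1},\dots,\pi_{i,D}$ of $GF(M_i)$. For each $v\in GF(M_i)$, form a packet $v$ of level $i$ whose children are $(j,\pi_{i,j}(v))$ for $j=1,\dots,D$. Its content $\mathbf U_v\in\Sigma^{kD^i\ell}$ is the concatenation of their contents.

\emph{3) Parity blocks.} Draw $F_i:GF(M_i)\times\Sigma^{kD^i\ell}\to\Sigma^{D^i\ell}$ from an $L$-wise independent family. The \emph{unmasked round} $i$ is the concatenation of the blocks $F_i(v,\mathbf U_v)$ in a fixed order of $v$. We call $(\pi_{i,1},\dots,\pi_{i,D},F_i)$ the \emph{seed} of round $i$.

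\emph{4) Mask.} Draw $r_i$ uniformly from a field $GF(P_i)$ of characteristic two. The \emph{tag} of round $i$ is $z_i=(i,r_i,\mathbf u(r_i))$, where $\mathbf u(\cdot)$ is the polynomial whose coefficients are the bits of the message. Repeat a word $G(z_i)\in\Sigma^b$ periodically, add it to the unmasked round, and transmit the sum.

It remains to specify $P_i$, $b$ and the table $G$. Let $c_0$ be an integer constant such that $n^{c_0}$ bounds the product of $(n+1)^T$, the number of sequences of $T$ seeds, and the output list size in Fact~\ref{f:frs}. None of these depends on the masks. Let $P_i$ be the least power of two with
\begin{equation}\label{e:Pi}
P_i\ge n^{2c_0+4}\prod_{j<i}P_j^2.
\end{equation}
Let $Z_i=\{i\}\times GF(P_i)^2$ and $Z=\bigcup_iZ_i$, and put
\[
b=\lceil12\alpha^{-2}\log_2|Z|\rceil,\qquad c=\lceil12\alpha^{-2}\log_2q\rceil,\qquad p=2^{-\alpha^2b/2}.
\]

\begin{definition}
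Two words $\mathbf a,\mathbf a'$ of length at most $b$ are \emph{close} if
\[
\LCS(\mathbf a,\mathbf a')>\gamma\,(|\mathbf a|+|\mathbf a'|)/2+\alpha b.
\]
The word $\mathbf a'$ is \emph{typical} if, for each $j\le b$, a uniform word of length $j$ is close to it with probability at most $p$. A \emph{short substring} of a codeword is a substring of length at most $b$ that lies in one round. A codeword is \emph{regular} if all its short substrings are typical.
\end{definition}

A \emph{frame} $\phi$ consists of a word of length at most $b$ and an offset in $\mathbb Z_b$. Let $\phi(z)$ be the sum of this word and the cyclic substring of $G(z)$ that has the same length and starts at the offset. Every short substring of round $i$ equals $\phi(z_i)$ for a frame determined by its location and the unmasked round. We take $G$ from the following claim, which is proved in Section~\ref{s:p1}.

\begin{claim}\label{c:mask}
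A table $G:Z\to\Sigma^b$ with the following properties can be found in deterministic polynomial time.
\begin{enumerate}
\item For every frame $\phi$, fewer than $c$ tags $z$ make $\phi(z)$ atypical.
\item For all frames $\phi,\phi'$, fewer than $3c$ tags $z$ have a \emph{partner}, that is, a tag $z'\ne z$ such that $\phi'(z')$ is typical and close to $\phi(z)$.
\end{enumerate}
\end{claim}

\subsection{Decoding}
Put $N=\lceil(1-\delta)n\rceil$ and
\[
N_\tau=\big\lceil(1-\delta-6\alpha)n-\gamma(T-\tau)n_0\big\rceil,\qquad 0\le\tau\le T.
\]
The definitions of $R$, $\gamma$ and $\alpha$ give
\begin{align}
(A+B)N_\tau-B\tau n_0&\ge(R-\varepsilon/4)n,\label{e:prefix}\\
N-N_\tau&\ge\gamma(T-\tau)n_0+6\alpha n-1.\label{e:tail}
\end{align}
In particular $0<N_0\le\dots\le N_T\le N$. The decoder runs stages $\tau=1,\dots,T$ in order. Stage $\tau$ has four parts.

\emph{(a) Guessing.} Try every way of splitting the first $N_\tau$ received symbols into consecutive words $\mathbf y_1,\dots,\mathbf y_\tau$ of length at most $n_0$. Try also every seed and every tag $z_i\in Z_i$ for the rounds $i\le\tau$. Under a given guess, let $X_v(\mathbf U)$ be the masked block that would be sent for packet $v$ if its content were $\mathbf U$.

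\emph{(b) Local checking.} Cut $\mathbf y_i$ into segments of length $\ell$ and drop the remainder. A \emph{window} $W$ of $\mathbf y_i$ consists of $j$ consecutive segments, where $1\le j\le D^i$. It is a guess for the location of a block. There are at most $D^iM$ windows. The \emph{gain} of $W$ is
\begin{equation}\label{e:gain}
g(W)=\big(\lfloor(A+B)j-BD^i\rfloor-1\big)^+\le D^i.
\end{equation}
By Fact~\ref{f:sub}, if $g(W)\ge1$ then $W$ is a subsequence of a uniform block with probability at most $Q^{-g(W)-1}$.

For each packet $v$ and integer $s\ge0$, the decoder builds a list $\mathcal L_v(s)$ of possible contents. For a leaf, $\mathcal L_v(s)$ is empty if $s<k$ and is $\Sigma^{k\ell}$ otherwise. For a packet $v$ of level $1\le i\le\tau$ with children $v_1,\dots,v_D$, let
\[
\mathcal S_v(s)=\bigcup_{s_1+\dots+s_D\le s}\mathcal L_{v_1}(s_1)\times\dots\times\mathcal L_{v_D}(s_D).
\]
Let $\mathcal N_v(s)$ be the set of all $\mathbf U$ for which some window $W$ of $\mathbf y_i$ satisfies
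\begin{equation}\label{e:check}
g(W)\ge1,\qquad\mathbf U\in\mathcal S_v(s+g(W)),\qquad W\text{ is a subsequence of }X_v(\mathbf U).
\end{equation}
Set $\mathcal L_v(s)=\mathcal S_v(s)\cup\mathcal N_v(s)$. These lists increase with $s$, and $\mathcal S_v(s)=\mathcal L_v(s)=\Sigma^{kD^i\ell}$ for $s\ge kD^i$. So only $s\le kD^i$ has to be computed.

\emph{(c) Outer decoding.} Each $\mathbf U\in\mathcal N_v(0)$ supplies one \emph{candidate} to each leaf below $v$. Discard the candidates of every leaf that has more than $\Lambda$ of them, and run the algorithm of Fact~\ref{f:frs}. Let $\mathcal U_\tau$ be the set of messages found over all guesses. It depends only on the first $N_\tau$ received symbols, and
\begin{equation}\label{e:U}
|\mathcal U_\tau|\le n^{c_0}\prod_{j\le\tau}P_j^2.
\end{equation}

\emph{(d) Final checking.} A message $\mathbf u'\in\mathcal U_\tau$ \emph{passes} if, for some choice of the encoder's randomness, its codeword is regular and contains $y_{N_\tau+1}\cdots y_N$ as a subsequence of rounds $\tau,\dots,T$. The decoder outputs the first message that passes and stops.

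\subsection{Discussion}
The unit subtracted in \eqref{e:gain} plays the role of the spare parity symbols of a GC code. It provides a factor $1/Q$, which outweighs the number of guessed locations. The decoder never requires the windows of different blocks to be consistent with each other, and this is why the search is polynomial.

The tags become longer from round to round. The decoder guesses the earlier tags, so its list grows with their number, and each new tag must be long enough to defeat that list.

The exponent of the running time is very large, so the construction is of theoretical interest only.

\section{List Decoding for Every Fraction of Deletions}\label{s:list}
The constant $\gamma_q$ enters only through the masks and the final check. Without them, the construction reaches the converse bound in the whole range.

\begin{theorem}\label{t:list}
Let $0<\delta<1-1/q$ and $\varepsilon>0$. For every large $n$ there is a code of rate at least $1-H_q(\delta)-\varepsilon$, with the complexity stated in Theorem~\ref{t:code}, whose decoder outputs $n^{\mathcal O(1)}$ messages. For every message and every online adversary, the list contains the message with probability $1-\mathcal O((\log n)/n)$.
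\end{theorem}

By Theorem~\ref{t:conv}, this rate is optimal even for lists of subexponential size. Theorem~\ref{t:list} is proved in the Appendix.

\section{Proof of Theorem~\ref{t:code}}\label{s:p1}
\subsection{Rate}
Since $P^f>Q^k/2^f$, the rate is at least
\[
(1-2\rho-o(1))\frac kT\ge R-\frac\varepsilon2-\frac1T-\frac\varepsilon4-o(1)\ge R-\varepsilon.
\]

\subsection{Complexity}
The numbers $Q^{kD^T}$, $P$, $|Z|$ and $q^b$ are polynomial in $n$. By Fact~\ref{f:ind}, so is the number of possible choices of the encoder's randomness. Hence every enumeration in Section~\ref{s:code}, including the test for typicality, ranges over a set of polynomial size. The remaining steps take polynomial time by Fact~\ref{f:frs} and Claim~\ref{c:mask}.

\subsection{Probability of Decoding Failure}
Fix the message $\mathbf u$, the adversary and the adversary's coins. The deletions in the first $i$ rounds are then determined by the encoder's randomness in those rounds.

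Fix $\tau$ for the moment. For $i\le\tau$, let $\mathbf y_i$ consist of those among the first $N_\tau$ received symbols that come from round $i$. Since $N_\tau$ is a fixed number, $\mathbf y_i$ is also determined by the randomness of the first $i$ rounds. We call these words, together with the true seeds and tags, the \emph{correct guess}. If the first $\tau$ rounds deliver at least $N_\tau$ symbols, the decoder tries this guess in stage $\tau$.

\begin{claim}\label{c:size}
With probability $1-\mathcal O(1/M)$, at most $\rho M/2$ leaves get more than $\Lambda$ candidates under the correct guess.
\end{claim}

\begin{claim}\label{c:res}
With probability $1-\mathcal O(1/M)$ the following holds. If the first $\tau$ rounds deliver at least $N_\tau$ symbols, then under the correct guess all but $\rho M/2$ leaves get their true content as a candidate, before any candidates are discarded.
\end{claim}

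Let $\mathcal V_i$ be the union of the sets $\mathcal U_\tau$ over those $\tau<i$ for which the first $i-1$ rounds deliver at least $N_\tau$ symbols. This set is determined before round $i$ begins.

\begin{claim}\label{c:far}
With probability at least $1-T/n$, the transmitted codeword $\mathbf x$ is regular and the following holds for every $i$. No short substring of round $i$ of $\mathbf x$ is close to a short substring of a regular codeword of a message in $\mathcal V_i\setminus\{\mathbf u\}$.
\end{claim}

We first deduce the theorem and then prove the claims. With probability $1-\mathcal O((\log n)/n)$, the conclusion of Claim~\ref{c:far} holds, as do those of Claims~\ref{c:size} and~\ref{c:res} for all $\tau$. We show that the decoder then outputs $\mathbf u$.

Let $\tau^*\ge1$ be the least $\tau$ for which the first $\tau$ rounds deliver at least $N_\tau$ symbols. It exists because $N_T\le N\le|\mathbf y|$. For $\tau\le\tau^*$, the first $\tau-1$ rounds deliver fewer than $N_{\tau-1}\le N_\tau$ symbols. Hence the received symbol $y_{N_\tau}$ comes from a round $j(\tau)\ge\tau$.

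\emph{The true message passes in stage $\tau^*$.} By Claims~\ref{c:size} and~\ref{c:res} and Fact~\ref{f:frs}, we have $\mathbf u\in\mathcal U_{\tau^*}$. The codeword $\mathbf x$ is regular, and all received symbols after $y_{N_{\tau^*}}$ come from rounds $\tau^*,\dots,T$.

\emph{No other message passes in a stage $\tau\le\tau^*$.} Suppose that $\mathbf u'\ne\mathbf u$ passes, with the regular codeword $\mathbf x'$. Let $\mathbf X$ consist of the rounds of $\mathbf x$ after round $j(\tau)$, and let $\mathbf X'$ consist of rounds $\tau,\dots,T$ of $\mathbf x'$. Round $j(\tau)$ delivers at most $n_0\le\alpha n$ symbols, so \eqref{e:tail} gives
\begin{equation}\label{e:low}
\LCS(\mathbf X,\mathbf X')\ge N-N_\tau-n_0\ge\gamma(T-\tau)n_0+5\alpha n-1.
\end{equation}
For every $i>j(\tau)$ we have $\mathbf u'\in\mathcal V_i$. By Claim~\ref{c:far}, no short substring of $\mathbf X$ is close to a short substring of $\mathbf X'$.

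Cut every round into $\lceil n_0/b\rceil$ intervals of length at most $b$. Take a longest common subsequence of $\mathbf X$ and $\mathbf X'$, and group its matches by the pair of intervals in which they lie. The matching is monotone, so there are at most $2(n/b+T)$ groups. Each group spans a pair of short substrings, and the substrings of different groups are disjoint. None of these pairs is close. Summing over the groups,
\[
\LCS(\mathbf X,\mathbf X')\le\gamma\,\frac{|\mathbf X|+|\mathbf X'|}2+2\alpha n+2\alpha Tb\le\gamma(T-\tau)n_0+3\alpha n+\mathcal O(\log n).
\]
The last step uses $|\mathbf X|\le(T-\tau)n_0$ and $|\mathbf X'|=(T-\tau+1)n_0$. For large $n$ this contradicts \eqref{e:low}, which proves the theorem.

\subsection{Proof of Claim~\ref{c:mask}}
Changing one symbol changes $\LCS$ by at most one. By Fact~\ref{f:lcs}, \eqref{e:gamma} and McDiarmid's inequality, independent uniform words of given lengths at most $b$ are close with probability at most $e^{-\alpha^2b}\le p^2$. By Markov's inequality and a union bound over the lengths, a uniform word is atypical with probability at most $bp$.

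Draw $G$ from a $2c$-wise independent family. Each $\phi(z)$ is then uniform. For a given frame, the first property fails with probability at most $(|Z|bp)^c$.

Suppose that the second property fails for $\phi,\phi'$. Take $3c$ offending tags and draw an arc from each to one of its partners. A loopless graph with out-degrees at most one is $3$-colorable. So there are $c$ offending tags such that none of their chosen partners is among them. There are at most $|Z|^{2c}$ choices of these tags and partners. Given the values of $G$ at the partners, its values at the $c$ tags are independent and uniform. By the definition of typicality, each choice is therefore offending with probability at most $p^c$.

For large $n$, the choice of $b$ gives $|Z|^2bp\le2^{-\alpha^2b/4}$. Both failure probabilities are thus at most $2^{-c\alpha^2b/4}\le q^{-3b}$. There are at most $2bq^b$ frames, so by a union bound some member of the family has both properties. The family has polynomial size, and each member can be tested in polynomial time. \hfill$\square$

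\subsection{Proof of Claim~\ref{c:size}}
Let $e_i=2D^i-2$. We show by induction on $i\le\tau$ that, except with probability $\mathcal O(1/Q)$, every packet $v$ of level $i$ satisfies
\begin{equation}\label{e:ind}
|\mathcal L_v(s)|\le M^{e_i}Q^s\qquad\text{for all }s\ge0.
\end{equation}
This is clear for $i=0$, and it is trivial whenever $s\ge kD^i$.

Condition on the first $i-1$ rounds, and suppose that \eqref{e:ind} holds at level $i-1$. Condition also on $r_i$ and on the permutations of round $i$. The sets $\mathcal S_v(s)$ of level $i$ are now fixed. The blocks $X_v(\mathbf U)$, indexed by the pairs $(v,\mathbf U)$, are still uniform and $L$-wise independent. In the union that defines $\mathcal S_v(s)$ we may restrict to $s_1,\dots,s_D\le kD^{i-1}$, which leaves $\mathcal O(1)$ terms. Since $De_{i-1}\le e_i-2$,
\begin{equation}\label{e:S}
|\mathcal S_v(s)|=\mathcal O(M^{e_i-2}Q^s).
\end{equation}

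Fix $s\le kD^i$ and any word $W$ of at most $D^i$ segments with $g(W)\ge1$. Let $Y$ be the number of pairs $(v,\mathbf U)$ that satisfy \eqref{e:check}. Using \eqref{e:S} and $Q\ge M^{4D^T}$,
\[
\mathbb EY\le\sum_v|\mathcal S_v(s+g(W))|\,Q^{-g(W)-1}\le M^{e_i}Q^{s-1}\le Q^{s-1/2}.
\]
By $L$-wise independence, $\mathbb E\binom YL\le(\mathbb EY)^L$. Also $\binom{LQ^s}L\ge Q^{sL}$. Markov's inequality gives
\[
\Pr(Y\ge LQ^s)\le Q^{-L/2}=Q^{-D^T-1}.
\]
There are $\mathcal O(Q^{D^T})$ pairs $(s,W)$. So, except with probability $\mathcal O(1/Q)$, we have $Y<LQ^s$ for all of them. This covers every possible word $W$, so it does not matter that $\mathbf y_i$ depends on $F_i$. Summing over the windows of $\mathbf y_i$,
\begin{equation}\label{e:N}
\sum_v|\mathcal N_v(s)|\le LD^iMQ^s.
\end{equation}
Since $e_i\ge2$, the bounds \eqref{e:S} and \eqref{e:N} give \eqref{e:ind} for large $M$.

Finally, apply \eqref{e:N} with $s=0$ at every level. The total number of candidates is at most $\sum_{i\le\tau}LD^{2i}M\le\rho\Lambda M/2$, and the claim follows. \hfill$\square$

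\subsection{Proof of Claim~\ref{c:res}}
\emph{Step 1: deficits.} For a packet $v$ of level $i\ge1$, consider the segments of $\mathbf y_i$ that come entirely from the block of $v$. They form a window, whose gain we denote by $g(v)$. If there is no such segment, put $g(v)=0$. Define the \emph{deficit} by $d(v)=k$ for leaves and
\[
d(v)=\big(d(v_1)+\dots+d(v_D)-g(v)\big)^+
\]
for a packet with children $v_1,\dots,v_D$.

By induction on the level, $\mathbf U_v\in\mathcal L_v(d(v))$. Indeed, the hypothesis for the children gives $\mathbf U_v\in\mathcal S_v(d(v)+g(v))$. This suffices if $g(v)=0$. If $g(v)\ge1$, then the window above shows that $\mathbf U_v\in\mathcal N_v(d(v))$.

Call a leaf \emph{resolved at level $i$} if it has an ancestor of level at most $i$ with deficit zero. The lowest such ancestor $v$ has a child of positive deficit. Hence $g(v)\ge1$ and $\mathbf U_v\in\mathcal N_v(0)$. So a leaf that is resolved at level $\tau$ gets its true content as a candidate.

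\emph{Step 2: the grouping is balanced.} Let $\chi$ be a function from the packets of level $i-1$ to $[0,k]$ that is determined by the first $i-1$ rounds, and condition on those rounds. Let $\bar\chi$ be its mean. For a packet $v$ of level $i$, put
\[
Y_v=\Big|\frac1D\sum_{j=1}^D\chi(v_j)-\bar\chi\Big|.
\]
The values $\pi_{i,j}(v)$ are independent and uniform, so $\mathbb EY_v\le k/(2\sqrt D)\le\eta/2$. For $v\ne v'$, the pair $(\pi_{i,j}(v),\pi_{i,j}(v'))$ is uniform among pairs of distinct elements. The children of $v$ and $v'$ are therefore within total variation distance $D/M_i$ of being independent, and $\operatorname{Cov}(Y_v,Y_{v'})\le k^2D/M_i$. By Chebyshev's inequality, except with probability $\mathcal O(1/M)$,
\begin{equation}\label{e:mix}
\avg_vY_v\le\eta.
\end{equation}
We apply this for every $i\le\tau$ to two functions: the normalized deficit $d(\cdot)/D^{i-1}$, and the fraction of the leaves of a packet that are unresolved at level $i-1$. Assume from now on that \eqref{e:mix} holds in all these cases.

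\emph{Step 3: the total gain.} For $v$ of level $i$, let $g_v=g(v)/D^i\in[0,1]$. Let $\bar g_i$ be the mean of $g_v$ at level $i$, and let $\Gamma_i=\bar g_1+\dots+\bar g_i$. A block that contributes $m$ symbols to $\mathbf y_i$ covers at least $m/\ell-2$ whole segments. Hence
\[
g(v)\ge(A+B)m/\ell-BD^i-2(A+B+1).
\]
If the first $\tau$ rounds deliver at least $N_\tau$ symbols, then $\sum_{i\le\tau}|\mathbf y_i|=N_\tau$. Sum the last inequality over all blocks and divide by $M$. With $t=\varepsilon T/10$, \eqref{e:prefix} and the choice of $D$ and $T$ give
\begin{equation}\label{e:G}
\Gamma_\tau\ge\frac{(A+B)N_\tau}{n_0}-B\tau-\frac{2(A+B+1)}{D-1}\ge(R-\varepsilon/4)T-1\ge k+2t+1.
\end{equation}

\emph{Step 4: the mean deficit decays.} Let $\mu_i$ be the mean of $d(v)/D^i$ at level $i$, so that $\mu_0=k$. Let $a_v$ be the mean normalized deficit of the children of $v$. Then $d(v)/D^i=(a_v-g_v)^+$ and $\avg_va_v=\mu_{i-1}$. For $\mu\ge0$ and $g\in[0,1]$ we have $(\mu-g)^+\le\mu-g\min(\mu,1)$. Together with \eqref{e:mix}, this gives
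\[
\mu_i\le\mu_{i-1}-\bar g_i\min(\mu_{i-1},1)+\eta.
\]
Let $\varphi(s)=e^s$ for $s\le0$ and $\varphi(s)=1+s$ for $s\ge0$. This function is convex and $\varphi'=\min(\varphi,1)$. Therefore $\varphi(s)-g\min(\varphi(s),1)\le\varphi(s-g)$. The map $\mu\mapsto\mu-g\min(\mu,1)$ is nondecreasing and $1$-Lipschitz, and $\mu_0=\varphi(k-1)$. By induction,
\begin{equation}\label{e:mu}
\mu_i\le\varphi(k-1-\Gamma_i)+i\eta.
\end{equation}

\emph{Step 5: most leaves are resolved.} Let $\nu_i$ be the fraction of leaves that are unresolved at level $i$. If $d(v)>0$, then $1-g_v+a_v\ge1$, and this expression is never negative. So the fraction of packets of level $i$ with positive deficit is at most $1-\bar g_i+\mu_{i-1}$. A leaf stays unresolved only if it lies in such a packet. By \eqref{e:mix} for the second function,
\begin{equation}\label{e:nu}
\nu_i\le(1-\bar g_i+\mu_{i-1})\nu_{i-1}+\eta\le e^{-\bar g_i}\nu_{i-1}+\mu_{i-1}+\eta.
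\end{equation}
Let $i_0$ be the first level with $\Gamma_{i_0}\ge k+t$. Since $\bar g_{i_0}\le1$, \eqref{e:G} gives $\Gamma_\tau-\Gamma_{i_0}\ge t$. By \eqref{e:mu}, we have $\mu_i\le e^{-t}+T\eta$ for $i\ge i_0$. Iterating \eqref{e:nu} from level $i_0$,
\[
\nu_\tau\le e^{-t}+T(e^{-t}+T\eta+\eta)=(T+1)e^{-t}+T(T+1)\eta\le\rho/2.
\]
This proves the claim. \hfill$\square$

\subsection{Proof of Claim~\ref{c:far}}
Fix $i$, and condition on the first $i-1$ rounds and on the seed of round $i$. This fixes $\mathcal V_i$ and the unmasked round $i$, which has at most $nb$ frames. The element $r_i$ is still uniform, and different values of $r_i$ give different tags.

Put $\Pi=\prod_{j<i}P_j^2$. By \eqref{e:U}, $|\mathcal V_i|\le Tn^{c_0}\Pi$. An unmasked codeword depends only on the message and the seeds. So the codewords of all messages in $\mathcal V_i$, over all choices of randomness, use at most $|\mathcal V_i|n^{c_0}nb$ frames. Exclude a value of $r_i$ in any of the following cases.
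\begin{enumerate}
\item $\mathbf u(r_i)=\mathbf u'(r_i)$ for some $\mathbf u'\in\mathcal V_i\setminus\{\mathbf u\}$. The polynomials have degree $\mathcal O(n)$, so this excludes $\mathcal O(n|\mathcal V_i|)$ values.
\item The tag $z_i$ makes a frame of round $i$ atypical. By Claim~\ref{c:mask}, this excludes at most $cnb$ values.
\item The tag $z_i$ has a partner for some frame $\phi$ of round $i$ and some frame $\phi'$ used by a message in $\mathcal V_i$. By Claim~\ref{c:mask}, this excludes at most $3c(nb)^2n^{c_0}|\mathcal V_i|$ values.
\end{enumerate}
For large $n$ the total is at most $n^{2c_0+3}\Pi$, which is at most $P_i/n$ by \eqref{e:Pi}.

Suppose that $r_i$ is not excluded. By the second case, all short substrings of round $i$ are typical. Let $\mathbf x'$ be a regular codeword of a message in $\mathcal V_i\setminus\{\mathbf u\}$. By the first case, every tag of $\mathbf x'$ differs from $z_i$. If a short substring of round $i$ were close to one of $\mathbf x'$, then $z_i$ would have a partner, contrary to the third case. A union bound over $i$ completes the proof. \hfill$\square$

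\section{Proof of Theorem~\ref{t:conv}}\label{s:p2}
Choose $\delta'\in(0,\delta)$ with $H_q(\delta')\ge H_q(\delta)-\varepsilon/4$. We first describe an adversary that ignores its budget.

\subsection{The adversary}
Cut the $n$ positions into consecutive intervals of length $w=\lceil n^{1/3}\rceil$, the last one possibly shorter. Let $w_t$ be the length of interval $t$, and let $d_t$ be the number of deletions made in it. Put $\zeta=n^{-2/3}$ and
\[
E_t=\sum_{j\le t}(d_j-\delta'w_j),\qquad\lambda_t=\zeta E_{t-1}^+,\qquad a_t=\frac q{q-1+q^{\lambda_t}}\in(0,1].
\]
At the start of interval $t$, the adversary sets a reference symbol to $0$. It keeps every symbol that equals the reference. Any other symbol is deleted with probability $a_t$; if it is kept, it becomes the new reference. This strategy is online.

The \emph{transcript} $\omega$ is the list of the outputs of the intervals. It determines the received word and all the numbers $d_t$ and $a_t$. Let $E(\omega)$ be the final value of $E_t$.

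\begin{claim}\label{c:sum}
For every $E\ge0$,
\[
\sum_{\omega:\,E(\omega)^+\ge E}\ \max_{\mathbf x\in\Sigma^n}\Pr(\omega\mid\mathbf x)\le q^{\,n(1-H_q(\delta'))-\zeta E^2/2+\mathcal O(n^{2/3}\log n)}.
\]
\end{claim}

\subsection{Probability of correct decoding}
Apply the claim with $E=(\delta-\delta')n$. For every input, the adversary makes more than $\delta n$ deletions with probability $q^{-\Omega(n^{4/3})}$. We make it legal by letting it stop deleting once its budget is used up. This changes the probability of any event by at most that amount.

Now let $K$ be the number of messages, and give the decoder the whole transcript. For any randomized encoder, $\Pr(\omega\mid\mathbf u)\le\max_{\mathbf x}\Pr(\omega\mid\mathbf x)$. By the claim with $E=0$, the list contains the message with probability at most
\[
\frac{q^{\varepsilon n/2}}K\sum_\omega\max_{\mathbf x}\Pr(\omega\mid\mathbf x)+q^{-\Omega(n^{4/3})}\le q^{-\varepsilon n/4+o(n)}.
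\]
This proves the theorem.

\subsection{Proof of Claim~\ref{c:sum}}
Fix the sequence $(d_t)$, and with it all $a_t$ and $\lambda_t$. Consider interval $t$, an input for it, and an output $y_1\cdots y_m$, where $m=w_t-d_t$.

At most one deletion pattern of the adversary turns this input into this output. Indeed, $y_m$ must come from the last occurrence of that symbol in the input, since a later occurrence would also have been kept. Likewise, $y_{m-1}$ must come from the last occurrence of its symbol before that position, and so on.

Put $y_0=0$, and let $r$ be the number of indices $j\ge1$ with $y_j\ne y_{j-1}$. If the pattern exists, its probability is $a_t^{d_t}(1-a_t)^r$, which does not depend on the input. The sum of this quantity over all outputs in $\Sigma^m$ is
\[
a_t^{d_t}\big(q-(q-1)a_t\big)^{w_t-d_t}
=\Big[a_t^{\delta'}\big(q-(q-1)a_t\big)^{1-\delta'}\Big]^{w_t}q^{-\lambda_t(d_t-\delta'w_t)},
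\]
where we used $q-(q-1)a_t=a_tq^{\lambda_t}$. As a function of $a_t$, the bracket is largest at $q\delta'/(q-1)$, where it equals $q^{1-H_q(\delta')}$. Multiplying over the intervals, the transcripts with the given sequence $(d_t)$ contribute at most
\[
q^{\,n(1-H_q(\delta'))-\zeta\sum_tE_{t-1}^+(E_t-E_{t-1})}.
\]
The function $s\mapsto(s^+)^2/2$ has the $1$-Lipschitz derivative $s^+$, and $|E_t-E_{t-1}|\le w_t$. Therefore
\[
\sum_tE_{t-1}^+(E_t-E_{t-1})\ge\frac{(E(\omega)^+)^2}2-\frac12\sum_tw_t^2\ge\frac{E^2}2-\frac{nw}2.
\]
Finally, $\zeta nw=\mathcal O(n^{2/3})$, and there are at most $(w+1)^{\lceil n/w\rceil}=q^{\mathcal O(n^{2/3}\log n)}$ sequences $(d_t)$. Summing over them proves the claim. \hfill$\square$

\section{Conclusion}
We showed that the online deletion channel has capacity $1-H_q(\delta)$ for $\delta\le\delta_q$, and list decoding capacity $1-H_q(\delta)$ for all $\delta<1-1/q$. Both are achieved by explicit polynomial time codes that guess and check one block at a time. The unique decoding capacity above $\delta_q$ remains open, and we do not know whether the formula stops holding exactly at $\delta_q$. It would also be valuable to make the exponent of the running time independent of the gap to capacity.

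\appendix[Proof of Theorem~\ref{t:list}]
Take $\beta=\delta$ in \eqref{e:beta}. Then $A,B>0$, condition \eqref{e:AB} holds, and $R=1-H_q(\delta)$. Choose the remaining parameters as in Section~\ref{s:code}, let $G$ be identically zero, and let the decoder output $\mathcal U_T$. The rate and complexity are as before, and \eqref{e:U} bounds the list size. The proofs of Claims~\ref{c:size} and~\ref{c:res} use neither the inequality in \eqref{e:gamma} nor any property of $G$. The $T$ rounds always deliver at least $N\ge N_T$ symbols. These two claims with $\tau=T$, together with Fact~\ref{f:frs}, give $\mathbf u\in\mathcal U_T$ with probability $1-\mathcal O((\log n)/n)$. \hfill$\square$

\end{document}
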